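# The measure equivalence classification of graph manifold groups and of right-angled Artin groups over trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach to each graph manifold a computable symmetric rational matrix, its *core*. Two graph manifold groups are measure equivalent if and only if their cores are proportional, and orbit equivalent if and only if their cores are equal. A decorated version of the core classifies graph manifolds up to commensurability. We deduce which right-angled Artin groups are measure equivalent to a given one defined by a tree of diameter at least 3. This answers a question of Horbez and Huang and solves the commensurability problem for right-angled Artin groups over trees. The measure equivalence classification extends to forests, and to 3-manifolds without hyperbolic pieces.

## 1. Introduction

A *coupling* of countable groups $G,H$ is a standard measure space $\Omega$ with commuting measure-preserving actions of $G$ and $H$, each having a fundamental domain of finite positive measure. We denote these measures by $|\Omega/G|$ and $|\Omega/H|$. The groups are *measure equivalent* (ME) if they have a coupling. They are *orbit equivalent* (OE) if they have free probability measure-preserving (p.m.p.) actions with the same orbits.

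### 1.1 Previous results

Write $A_\Gamma$ for the right-angled Artin group (RAAG) of a finite simple graph $\Gamma$. Horbez and Huang classified the RAAGs with finite outer automorphism group up to ME [HH1]. Using work of Escalier and Horbez [EH], they then found all RAAGs that are ME to such a group [HH2]. The general problem is open, even for square-free graphs [AGH].

Trees are the basic test case. Behrstock and Neumann proved that all RAAGs over trees of diameter at least 3 are quasi-isometric, as are all closed graph manifold groups [BN1]. Horbez and Huang asked whether these RAAGs are all ME [HH1, open question 3]. The known invariants do not separate them: their $\ell^2$-Betti numbers vanish, their cost is 1, and their untransvectable extension graphs [EH] are isomorphic. To my knowledge, no two graph manifold groups had been shown to be measure inequivalent.

Commensurability of RAAGs over trees was settled for diameter at most 4 and for paths by Casals-Ruiz, Kazachkov and Zakharov [CKZ1, CKZ2]. For general trees they gave a necessary condition, and decidability remained open; see also [BGT]. For graph manifolds, Neumann constructed numerical commensurability invariants [N2], and Wang–Wu and Yu–Wang proved that homeomorphic finite covers have the same degree [WW, YW].

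### 1.2 The invariant

A *system* on a finite set $V$ is a triple $(K,D,B)$. Here $K$ is a nonzero symmetric $V\times V$ matrix with nonnegative entries, $D$ is a real diagonal matrix, and $B\subseteq V$. We identify systems that differ by relabelling $V$, and put $c(K,D,B)=(cK,cD,B)$. A matrix $K$ alone is regarded as the system $(K,0,V)$.

A system $(K_0,D_0,B_0)$ on $I$ is a *quotient* of $(K,D,B)$ if there are a surjection $\pi:V\to I$ and weights $w_v>0$, with sum 1 on each fibre of $\pi$, such that $B=\pi^{-1}(B_0)$ and

$$\sum_{u\in\pi^{-1}(j)}K(v,u)\,w_u=K_0(\pi v,j),\qquad D(v)\,w_v=D_0(\pi v)\tag{1}$$

for all $v\in V$ and $j\in I$. Every system has a unique quotient of smallest size (Proposition 2.2), which we call its *core*.

A *graph manifold* is a compact connected oriented irreducible 3-manifold $M$, with empty or toral boundary, whose JSJ pieces are Seifert fibred, and which is neither Seifert fibred nor a Sol manifold. Suppose first that no piece is an $I$-bundle over the Klein bottle. Let $V$ be the vertex set of the JSJ graph, and use the following notation.

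* $\beta_v>0$ is minus the Euler characteristic of the base orbifold of the piece $v$.
* $b_e\ge1$ is the intersection number of the two fibres on the JSJ torus $e$.
* $B_M$ is the set of pieces meeting $\partial M$.
* For $v\notin B_M$, $k_v$ is the Euler number of the Seifert manifold obtained by filling the piece $v$ along the adjacent fibres. For $v\in B_M$, put $k_v=0$.

Summing over oriented edges, set

$$K_M(u,v)=\frac1{\beta_u\beta_v}\sum_{e:u\to v}\frac1{b_e},\qquad D_M(v)=\frac{k_v}{\beta_v^2}.$$

Let $\kappa(M)$ be the core of $K_M$, and $\kappa^+(M)$ the core of $(K_M,D_M,B_M)$. Both are divided by $n$ in an $n$-sheeted cover (Lemma 3.1). This rule defines them for all graph manifolds, since Klein bottle pieces disappear in a finite cover.

### 1.3 New results

**Theorem A.** *Let $M,M'$ be graph manifolds, with fundamental groups $G,H$.*

1. *$G$ and $H$ are ME if and only if $\kappa(M)=c\,\kappa(M')$ for some $c>0$. Every coupling then satisfies $|\Omega/H|=c\,|\Omega/G|$.*
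2. *$G$ and $H$ are OE if and only if $\kappa(M)=\kappa(M')$.*

Let $\operatorname{vol}(G)$ be the reciprocal of the largest entry of $\kappa(M)$. By Theorem A, it scales under ME like a nonzero $\ell^2$-Betti number. In particular, the orbit relation of every free ergodic p.m.p. action of $G$ has trivial fundamental group.

**Theorem B.** *Two graph manifolds $M,M'$ have finite covers that are homeomorphic, preserving orientation, if and only if $\kappa^+(M)$ and $\kappa^+(M')$ are proportional.*

Reversing the orientation replaces $D$ by $-D$, so this also decides unoriented commensurability.

Let $\Gamma$ be a tree of diameter at least 3. For each vertex $v$ of degree $d_v\ge2$, take the product of a circle with a disc having one hole for each neighbour of $v$. Glue adjacent pieces by exchanging the two circle factors. The result is a graph manifold with group $A_\Gamma$, all of whose pieces meet the boundary [BN1]. Its matrix is indexed by the non-leaf vertices:

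$$K_\Gamma(u,v)=\frac1{(d_u-1)(d_v-1)}\ \text{ if $u,v$ are adjacent,}\qquad K_\Gamma(u,v)=0\ \text{ otherwise.}$$

Let $\kappa(\Gamma)$ be its core. For any graph $\Lambda$, let $\bar\Lambda$ be obtained by identifying vertices with equal stars. Then $A_\Lambda$ is a graph product of free abelian groups over $\bar\Lambda$, so it is OE to $A_{\bar\Lambda}$ [HH1, Proposition 4].

**Theorem C.** *Let $\Gamma$ be a tree of diameter at least 3, and let $\Lambda$ be any finite simple graph. The following are equivalent.*

1. *$A_\Lambda$ is ME to $A_\Gamma$.*
2. *$\bar\Lambda$ is a tree of diameter at least 3, and $\kappa(\bar\Lambda)$ is proportional to $\kappa(\Gamma)$.*
3. *$A_{\bar\Lambda}$ is commensurable to $A_\Gamma$.*

*In that case, $A_\Lambda$ and $A_\Gamma$ are OE if and only if $\kappa(\bar\Lambda)=\kappa(\Gamma)$.*

Theorem D in Section 7 treats connected sums and forests. All the criteria are decidable from the numerical data.

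**Examples.** The path with three edges has core $(1/2)$. Every graph manifold made of two pieces with hyperbolic base glued along one torus also has a $1\times1$ core. Its group is therefore ME to that RAAG, even when the manifold is closed.

Now take the tree whose non-leaf vertices form a path with degrees $2,2,n+1$, where $n\ge2$. Its matrix is

$$\begin{pmatrix}0&1&0\\1&0&1/n\\0&1/n&0\end{pmatrix}.$$

Identifying the indices 1 and 3 in (1) would force $w_2=w_2/n$. Identifying 2 with exactly one of them would force a nonzero entry to vanish. So this matrix is its own core. These trees give infinitely many ME classes, and the answer to the question of Horbez and Huang is negative. Closed graph manifolds with three pieces give infinitely many classes in the same way.

**Sources of ideas.** Recovering a tree from a coupling follows Adams [Ad] and Kida [Ki]. The main new step measures how a coupling stretches each fibre, and computes the covolume of a mixed group, made of one fibre of $G$ and an adjacent fibre of $H$. This is a measured counterpart of the mixed edge labels in [CKZ2]. Section 2 is modelled on fractional isomorphism of graphs [RSU]. Leighton's theorem was applied to 3-manifolds in [BN2]. Section 4 builds on [Ga3] and [CGMT].

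## 2. Cores

A *correspondence* between systems $(K,D,B)$ on $V$ and $(K',D',B')$ on $V'$ is a pair $P,Q$ of nonnegative $V\times V'$ matrices such that:

* $P$ and $Q$ have the same support, and on it $v\in B\Leftrightarrow v'\in B'$;
* the rows of $P$ and the columns of $Q$ have sum 1;
* $KQ=PK'$ and $DQ=PD'$.

**Lemma 2.1.** *Two systems with a correspondence have a common quotient.*

*Proof.* Consider the Markov chain on $V\sqcup V'$ that moves from $v$ to $v'$ with probability $P(v,v')$, and from $v'$ to $v$ with probability $Q(v,v')$. Since the supports agree, the states split into closed irreducible classes $V_i\sqcup V_i'$, $i\in I$. The stationary measure of the class $j$ gives probability vectors $x_j,y_j$, with supports exactly $V_j,V_j'$, such that $x_j=Qy_j$ and $y_j=P^{\mathsf T}x_j$.

Put $f=Kx_j$ and $g=K'y_j$. By symmetry of $K$ and $K'$,

$$f=KQy_j=Pg,\qquad g=(PK')^{\mathsf T}x_j=(KQ)^{\mathsf T}x_j=Q^{\mathsf T}f.$$

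Thus $(f,g)$ is harmonic for the chain, so it is constant on each class $V_i\sqcup V_i'$. Its value there is $K_0(i,j)=x_i^{\mathsf T}Kx_j$, which is symmetric in $i,j$. The same argument applies to $D,D'$. Hence (1) holds for both systems with the same quotient, the weights being given by the $x_j$ and $y_j$. ∎

**Proposition 2.2.** *Every system has a unique quotient of smallest size. A system has the same core as each of its quotients. The core of a rational system is rational, is computable, and can be realised with rational weights.*

*Proof.* Let $\Pi$ be the $V\times I$ indicator matrix of $\pi$, and let $X(v,i)=w_v\Pi(v,i)$. Then (1) reads $KX=\Pi K_0$ and $DX=\Pi D_0$. In particular, quotients compose.

Given two quotients of one system, put $P=X_1^{\mathsf T}\Pi_2$ and $Q=\Pi_1^{\mathsf T}X_2$. Both are supported on the pairs of fibres that intersect, and they have the required row and column sums. Moreover

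$$K_1Q=X_1^{\mathsf T}KX_2=PK_2,$$

and likewise for $D$. By Lemma 2.1, the two quotients have a common quotient. This proves the first two assertions.

For a rational system and a fixed $\pi$, the conditions on $(w,K_0,D_0)$ are rational linear equations and strict inequalities. Their solvability is decidable, and implies solvability over $\mathbb Q$. There are finitely many partitions of $V$ to try. ∎

## 3. Finite covers and the proof of Theorem B

**Lemma 3.1.** *If $\tilde M\to M$ is a connected $n$-sheeted cover, then $\kappa^+(M)=n\kappa^+(\tilde M)$ and $\kappa(M)=n\kappa(\tilde M)$.*

*Proof.* We may assume that $M$ has no Klein bottle piece. Let the piece $x$ of $\tilde M$ cover the piece $v=\pi(x)$, with degree $a_x$ on the fibre and $q_x$ on the base. The standard covering formulas [LW, N2] are

$$\beta_x=q_x\beta_v,\qquad k_x=q_xk_v/a_x,\qquad b_{\tilde e}=a_xa_yb_e/d_{\tilde e},$$

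where the torus $\tilde e:x\to y$ covers $e$ with degree $d_{\tilde e}$. For fixed $x$ and $e$, these degrees have sum $a_xq_x$.

The weights $w_x=a_xq_x/n$ have sum 1 on each fibre of $\pi$, and

$$\sum_{\pi(y)=u}nK_{\tilde M}(x,y)w_y=\sum_{e:v\to u}\ \sum_{\tilde e\text{ at }x\text{ over }e}\frac{d_{\tilde e}}{a_xq_x\,b_e\beta_v\beta_u}=K_M(v,u).$$

Also $nD_{\tilde M}(x)w_x=D_M(v)$ and $B_{\tilde M}=\pi^{-1}(B_M)$. Apply Proposition 2.2. ∎

This proves necessity in Theorem B.

Call $M$ *plumbed* if each piece is $\Sigma_v\times S^1$, with $\Sigma_v$ an orientable hyperbolic surface, and every $b_e$ equals 1. We use three known facts.

* **(F1)** Every graph manifold has a plumbed finite cover in which all $\Sigma_v$ have positive genus [LW], [KL, Lemma 2.1].
* **(F2)** Let $\Sigma$ be a compact orientable surface of positive genus. Prescribe a partition of $q$ for each boundary circle. A connected $q$-sheeted cover with these boundary degrees exists if the total number of parts has the parity of $q\chi(\Sigma)$ [N3, Lemma 3.2].
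* **(F3)** Two finite connected vertex-coloured graphs with isomorphic coloured universal covers have a common finite coloured cover [Le, N4].

Orient the fibres of a plumbed manifold. This orients the bases. On each JSJ torus, the fibre of either piece maps with degree $\pm1$ to the corresponding boundary circle of the other base. The two signs agree, because the pieces induce opposite orientations on the torus. Reversing one fibre changes the signs by a coboundary of the JSJ graph. So after a cover of degree at most 2, we may take all signs positive. We then call $M$ *positively plumbed*.

The piece $v$ is now an oriented circle bundle with a section over each glued boundary circle, given by the adjacent fibre. Let $r_v$ be the number of unglued circles. If $r_v>0$, the sections extend over $\Sigma_v$. If $r_v=0$, the bundle with these sections is classified by its relative Euler number $k_v$. Gluing exchanges fibre and section. Thus a positively plumbed manifold is determined by its graph and the labels $(\beta_v,r_v,k_v)$, as in [N1].

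*Proof of sufficiency in Theorem B.* By Lemma 3.1 and (F1), we may assume that $M,M'$ are positively plumbed, with bases of positive genus. Write

$$\kappa^+(M)=c\,\kappa^+(M')=(K_0,D_0,B_0).$$

By Proposition 2.2, $c$ is rational and we may use rational weights. Put $\ell_v=w_v/\beta_v$ for the pieces of $M$, and $\ell_v=cw_v/\beta_v$ for those of $M'$. Call $\pi(v)$ the colour of $v$. For every piece $v$ of colour $i$, in either manifold, (1) becomes

$$\sum_{e:v\to u,\ \pi(u)=j}\ell_u=\beta_vK_0(i,j),\qquad k_v\ell_v=\beta_vD_0(i).\tag{2}$$

Choose positive integers $a,r,R$, common to both manifolds, such that:

* every $a_v=a/\ell_v$ is an integer;
* $r$ is a multiple of every nonzero $2r_v$;
* every $q_v=R/\beta_v$ is an integer divisible by $r$ and by all the numbers $2a_u$.

By (F2), $\Sigma_v$ has a connected $q_v$-sheeted cover with the following boundary. Over the circle of an edge $v\to u$ there are $q_v/a_u$ circles of degree $a_u$. Over each unglued circle there are $r/r_v$ circles of equal degree. The parity condition holds because these numbers and $q_v$ are even.

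Pull back the circle bundle and its boundary sections. When $r_v=0$, the relative Euler number becomes $q_vk_v$, a multiple of $a_v$. So in all cases there is a fibrewise $a_v$-fold cover $\tilde M_v$ to which the sections lift. Its Euler number is $q_vk_v/a_v$. Each of its tori over $e:v\to u$ corresponds to the subgroup $\langle z_v^{a_v},z_u^{a_u}\rangle$, where $z_v,z_u$ are the fibres.

For a sufficiently divisible $n$, take $n/(a_vq_v)$ copies of each $\tilde M_v$. Over each side of the torus $e$ there are then $n/(a_ua_v)$ tori, all corresponding to the same subgroup. Pair them, glue by lifts of the gluing map, and take a connected component. This gives positively plumbed finite covers of $M$ and of $M'$.

By (2), a piece of colour $i$ in either cover has

* $\beta=R$ and $k=(R/a)D_0(i)$;
* $r$ unglued tori if $i\in B_0$, and none otherwise;
* exactly $(R/a)K_0(i,j)$ outgoing edges to pieces of colour $j$.

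The two coloured JSJ graphs therefore have the same universal cover. By (F3) they have a common finite cover. The induced covers of the two manifolds are positively plumbed with the same labelled graph, so they are homeomorphic, preserving orientation. ∎

## 4. Removing a handle preserves orbit equivalence

The next lemma is a form of Gaboriau's theorem that a commutator of generators is a measure free factor [Ga3]. We include a proof, using the duality argument of [CGMT].

**Lemma 4.1.** *Let $F=F(a,b)$ and $\gamma=[a,b]$. There are a free p.m.p. action of $F$ on a space $(Y,\nu)$ and an automorphism $s$ of $Y$ such that $\gamma,s$ define a free action of a free group of rank 2 with the same orbits.*

*Proof.* The Cayley complex of $\langle a,b,\gamma\mid [a,b]=\gamma\rangle$ is the universal cover of a one-holed torus, tiled by pentagons. Its boundary consists of the $\gamma$-edges. The graph dual to the $a$- and $b$-edges is a 4-regular tree.

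Let $Y$ be the space of independent uniform labels on the edges of this tree. The action of $F$ on $Y$ is free and mixing. The labels equivariantly determine a spanning forest all of whose components are one-ended, namely the wired minimal spanning forest [LPS].

Orient this forest towards its ends. Each pentagon has one exit side, distinct pentagons have distinct exit sides, and only finitely many pentagons lie upstream of a given one. Delete all exit sides from the Cayley graph. The graph stays connected. Indeed, the endpoints of an exit side are joined by the other four sides of its pentagon, each of which is either retained or the exit side of an upstream pentagon. Now use induction on the number of upstream pentagons.

The orbit relation is therefore generated by $\gamma$ and by restrictions $a|_{Y_a}$ and $b|_{Y_b}$. There is one orbit of pentagons, and one edge was deleted per pentagon, so $\nu(Y_a)+\nu(Y_b)=1$. Since $\gamma$ is ergodic, there are measure-preserving bijections

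$$\phi_1:Y\setminus Y_a\to Y_b,\qquad \phi_2:bY_b\to Y\setminus aY_a$$

that are piecewise powers of $\gamma$. Put $s=a$ on $Y_a$, and $s=\phi_2b\phi_1$ elsewhere.

Then $\gamma,s$ generate the orbit relation. This relation has cost 2, and a graphing that attains a finite cost is a treeing [Ga1]. So the action of $F(\gamma,s)$ is free. ∎

**Proposition 4.2.** *Let $M$ be a graph manifold, or a circle bundle over a hyperbolic surface. Let $\Sigma_0\times S^1$ be a union of fibres in the interior of a Seifert piece, where $\Sigma_0$ is a one-holed torus. Obtain $M^\circ$ by replacing $\Sigma_0$ with a pair of pants, creating two new boundary tori. Then $\pi_1M$ and $\pi_1M^\circ$ are OE.*

*Proof.* Let $z$ be the fibre. We have $\pi_1M=A*_CE$ and $\pi_1M^\circ=A*_CE^\circ$, where

$$C=\langle\gamma,z\rangle,\qquad E=F(a,b)\times\langle z\rangle,\qquad E^\circ=F(\gamma,s)\times\langle z\rangle.$$

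Let $E$ act on the space $Y$ of Lemma 4.1 through $F=F(a,b)$. Coinduce to $\pi_1M$, and take the product with a free action. This gives a free p.m.p. action of $\pi_1M$ on a space $X$, with an $E$-equivariant factor map $p:X\to Y$.

Write $s(y)=\sigma(y)y$ with $\sigma(y)\in F$, and define $s(x)=\sigma(p(x))x$. This automorphism of $X$ commutes with $z$. Since $p$ is injective on each $F$-orbit, $F(\gamma,s)$ acts simply transitively on each $F$-orbit in $X$. Hence $E^\circ$ acts simply transitively on each $E$-orbit, extending the given action of $C$.

We obtain an action of $A*_CE^\circ$ with the same orbits as $A*_CE$. An element of $E^\circ\setminus C$ moves each point as some element of $E\setminus C$ does. So a reduced word moves each point as a reduced word of $A*_CE$ does, and the new action is free. ∎

For graph manifolds, this operation changes neither $\beta_v$ nor $b_e$. Thus $K_{M^\circ}=K_M$.

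## 5. The core is an invariant of couplings

We ignore null sets. Suppose a countable group $L$ acts on a measure space $W$, preserving the measure, with a fundamental domain. For an invariant function $f\ge0$, write $\int_{W/L}f$ for its integral over that domain. If $\phi$ is an equivariant map from $W$ to a countable $L$-set $S$, then

$$\int_{W/L}f=\sum_{s\in S/L}\int_{\phi^{-1}(s)/L_s}f.\tag{3}$$

Let $M$ be plumbed, and let $G=\pi_1M$ act on its Bass–Serre tree $T$. A vertex group $G_v$ has a central fibre subgroup $Z_v\cong\mathbb Z$, and $F_v=G_v/Z_v$ is free of rank $\beta_v+1$. The edge $uv$ has stabiliser $Z_u\times Z_v$. The boundary subgroups of a hyperbolic surface form a malnormal family, so a path of length 2 with midpoint $v$ has stabiliser $Z_v$. Consequently:

* paths of length 3 have trivial stabiliser;
* $G_v$ has no finite orbit of vertices except $\{v\}$;
* an edge group has no finite orbit of vertices except the endpoints of its edge.

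### 5.1 Invariant sections

An *$(N,L)$-space* is a standard measure space $W$ of positive measure, with commuting measure-preserving actions of countable groups $N,L$, both having fundamental domains, such that $|W/L|<\infty$. For $A\le N$, an *$A$-section* is a measurable map from $W$ to an $L$-space that is $L$-equivariant and $A$-invariant.

**Lemma 5.1.** *Let $W$ be an $(N,L)$-space and $S$ a countable $L$-set.*

*(a) If $L$ acts freely on $S$ and there is an $N$-section to $S$, then $N$ is finite.*

*(b) Suppose that $S$ has amenable stabilisers. Suppose there are $L$-equivariant maps $\mu_n:W\to\operatorname{Prob}(S)$ with $\|\mu_n(g\omega)-\mu_n(\omega)\|_1\to0$ almost everywhere, for each $g\in N$. Then $N$ is amenable. This applies in particular if there is an $N$-section to $S$.*

*Proof.* (a) By (3), some fibre of the section is an $N$-invariant set of finite positive measure. Since $N$ has a fundamental domain, it is finite.

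(b) The functions $\mu_n(\omega)(s)$ have integral $|W/L|$ on

$$(W\times S)/L=\bigsqcup_{s\in S/L}W/L_s.$$

By dominated convergence they are asymptotically $N$-invariant in $L^1$. So this space has an $N$-invariant mean.

A fundamental domain for $N$ gives an $N$-equivariant unital positive map $\ell^\infty(N)\to L^\infty(W)$. Averaging with an invariant mean on $L_s$ gives such a map $L^\infty(W)\to L^\infty(W/L_s)$. Composing, we obtain an invariant mean on $N$. ∎

**Lemma 5.2.** *Let $W$ be an $(N,L)$-space, where $N$ is nonamenable and has an infinite cyclic normal subgroup $Z$.*

*(a) If $L$ acts without inversions on a countable tree $T$ with amenable edge stabilisers, there is a $Z$-section to $V(T)$.*

*(b) If $L$ is the group of a plumbed graph manifold and $T$ is its Bass–Serre tree, there is a unique $N$-section to $V(T)$.*

*(c) If $Z'\lhd L$ is cyclic and $L/Z'$ is a free product of abelian groups, there is a $Z$-section to $L/Z'$.*

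*Proof.* Fix an $L$-invariant orientation of the tree. A nonempty bounded set of vertices then equivariantly determines a vertex: its centre, or the origin of its central edge.

(a) The space $\bar T=V(T)\cup\partial T$ is compact and metrisable in the topology generated by half-trees. The $L$-equivariant maps $W\to\operatorname{Prob}(\bar T)$ form a nonempty weak-\* compact convex set. The amenable group $Z$ fixes a point $\mu$ of it. Replace $\mu(\omega)$ by $\sum_{g\in N}c_g\mu(g\omega)$, where the $c_g$ are positive with sum 1. This is still a $Z$-section, and its measure class is now $N$-invariant.

Consider the $N\times L$-invariant set where $\mu(\omega)$ is carried by one or two points of $\partial T$. Choose an $L$-equivariant map $o:W\to V(T)$. Let $\mu_n(\omega)$ be the uniform measure on the first $n$ edges of the ray from $o(\omega)$ to an atom of $\mu(\omega)$, averaged equally over the atoms. Then

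$$\|\mu_n(g\omega)-\mu_n(\omega)\|_1\le 2\,d(o(g\omega),o(\omega))/n.$$

By Lemma 5.1(b), this set is null.

Now add the restriction of $\mu(\omega)$ to $V(T)$ and the image of $\mu(\omega)^{\otimes3}$ under the median map on triples of distinct ends. The result is a nonzero finite measure on $V(T)$. Its atoms of maximal mass form a finite set, which determines the required vertex.

(b) Let $\phi$ be given by (a). Each $\phi(g\,\cdot)$, $g\in N$, is a $Z$-section. By Lemma 5.1(a), two $Z$-sections are almost everywhere at distance at most 2. So $\{\phi(g\omega):g\in N\}$ is bounded, and it determines an $N$-section. Where two $N$-sections differ, the first edge between them is an $N$-section to the edge set. By Lemma 5.1(b), this happens only on a null set.

(c) Apply (a) to the Bass–Serre tree of the free product, obtaining $\phi$. The vertex stabilisers in $L$ are amenable. So by Lemma 5.1(b), for almost every $\omega$ some $g\in N$ has $\phi(g\omega)\ne\phi(\omega)$. Take the first such $g$ in a fixed enumeration, and the first edge from $\phi(\omega)$ to $\phi(g\omega)$. This is a $Z$-section to the edge set, whose orbits are copies of $L/Z'$. ∎

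### 5.2 From a coupling to a correspondence

**Proposition 5.3.** *Let $M,M'$ be plumbed, and let $\Omega$ be a coupling of their groups $G,H$. Put $c=|\Omega/H|/|\Omega/G|$. Then there is a correspondence between $K_M$ and $cK_{M'}$.*

*Proof.* Let $T,T'$ be the Bass–Serre trees. Vertices and edges of $T'$ carry primes.

**Step 1: a bijection on vertices.** For $v\in V(T)$, let $\omega\mapsto\theta_\omega(v)$ be the $G_v$-section to $V(T')$ given by Lemma 5.2(b). By uniqueness,

$$\theta_{gh\omega}=h\,\theta_\omega\,g^{-1}\qquad(g\in G,\ h\in H).$$

Define $\theta'_\omega:V(T')\to V(T)$ symmetrically. Put $\Omega_{v,v'}=\{\omega:\theta_\omega(v)=v'\}$. By (3), $|\Omega_{v,v'}/H_{v'}|$ is finite. The function

$$u\longmapsto\big|\{\omega\in\Omega_{v,v'}:\theta'_\omega(v')=u\}/H_{v'}\big|$$

is summable and $G_v$-invariant, so it is supported on $\{v\}$. By symmetry, $\theta'_\omega=\theta_\omega^{-1}$. In particular, each non-null $\Omega_{v,v'}$ is a coupling of $G_v$ and $H_{v'}$.

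**Step 2: adjacency.** Let $e=uv$ be an edge, and suppose $d(u',v')\ge2$. Choose an interior vertex $x'$ of $[u',v']$. It is fixed by $L=H_{u'}\cap H_{v'}$. The function

$$x\longmapsto\big|(\Omega_{u,u'}\cap\Omega_{v,v'}\cap\Omega_{x,x'})/L\big|$$

is summable by (3), is $G_e$-invariant, and vanishes at $u$ and $v$. So it vanishes identically. By symmetry, $\theta_\omega$ is an isomorphism of trees.

For oriented edges, put $\Omega_{e,e'}=\{\omega:\theta_\omega(e)=e'\}$.

**Step 3: the stretch of a fibre.** Let $W=\Omega_{v,v'}$ be non-null. Applying Lemma 5.2(c) in both directions gives $Z_v\times Z_{v'}$-invariant maps

$$\alpha:W\to F_v,\qquad\alpha':W\to F_{v'},$$

which are respectively $G_v$- and $H_{v'}$-equivariant.

On the σ-algebra $\mathcal I$ of $Z_v\times Z_{v'}$-invariant subsets of $W$, define

$$m_1(E)=|E/Z_v|,\qquad m_2(E)=|E/Z_{v'}|.$$

The fibres of $\alpha$ have $m_1$-measure $|W/G_v|$, and those of $\alpha'$ have $m_2$-measure $|W/H_{v'}|$. So both measures are σ-finite. They have the same null sets, and both are $G_v\times H_{v'}$-invariant. Hence

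$$\lambda_{v,v'}=dm_2/dm_1:W\to(0,\infty)$$

is well defined and $G_v\times H_{v'}$-invariant.

**Step 4: the vertex identities.** We claim that

$$\int_{W/G_v}\lambda_{v,v'}=\frac{\beta_v}{\beta_{v'}}|W/H_{v'}|,\qquad \int_{W/H_{v'}}\lambda_{v,v'}^{-1}=\frac{\beta_{v'}}{\beta_v}|W/G_v|.\tag{4}$$

The groups $F_v,F_{v'}$ act on the standard measure space associated with $(\mathcal I,m_2)$, with fundamental domains $\alpha^{-1}(1)$ and $\alpha'^{-1}(1)$. On the invariant set $W_n=\{\lambda_{v,v'}\le n\}$, these domains have the finite measures

$$\int_{W_n/G_v}\lambda_{v,v'}\qquad\text{and}\qquad|W_n/H_{v'}|.$$

So for large $n$ we have a coupling of two free groups, whose first $\ell^2$-Betti numbers are $\beta_v$ and $\beta_{v'}$. By Gaboriau's proportionality theorem [Ga2], the ratio of the two measures is $\beta_v/\beta_{v'}$. Letting $n\to\infty$ gives the first identity. The second is symmetric.

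**Step 5: the edge identity.** Let $e:u\to v$ and $e':u'\to v'$. For every $G_e\times H_{e'}$-invariant set $U\subseteq\Omega_{e,e'}$, we claim that

$$\int_{U/(Z_u\times Z_v)}\lambda_{v,v'}=\big|U/(Z_u\times Z_{v'})\big|=\int_{U/(Z_{u'}\times Z_{v'})}\lambda_{u,u'}^{-1}.\tag{5}$$

The group $Z_u$ embeds in $F_v$. Pull back a set of representatives of $Z_u\backslash F_v$ by the map $\alpha$ on $\Omega_{v,v'}$. This gives a fundamental domain $E$ for $Z_u$ on $U$ that is $Z_v\times Z_{v'}$-invariant. So $Z_u\times Z_{v'}$ has a fundamental domain on $U$, of measure

$$|E/Z_{v'}|=m_2(E)=\int_E\lambda_{v,v'}\,dm_1=\int_{U/(Z_u\times Z_v)}\lambda_{v,v'}.$$

Likewise $Z_{v'}$ embeds in $F_{u'}$. The map $\alpha'$ on $\Omega_{u,u'}$ gives a $Z_u\times Z_{u'}$-invariant fundamental domain $E'$ for $Z_{v'}$ on $U$. The middle term of (5) therefore also equals

$$|E'/Z_u|=\int_{E'/Z_{u'}}\lambda_{u,u'}^{-1},$$

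which is the right-hand term.

**Step 6: summation.** Let $\mu(e,e')$ be the common value in (5) for $U=\Omega_{e,e'}$. Put

$$p(v,v')=|\Omega_{v,v'}/H_{v'}|,\qquad q(v,v')=|\Omega_{v,v'}/G_v|.$$

These numbers depend only on orbits, so we now index them by the finite JSJ graphs. The matrices $p,q$ have the same support. By (3), the rows of $p$ have sum $|\Omega/H|$, and the columns of $q$ have sum $|\Omega/G|$.

Fix $v$ and $e':u'\to v'$. Apply (3) to the $G_v$-equivariant map $\omega\mapsto\theta_\omega^{-1}(e')$ on $\Omega_{v,v'}$. With (4) and the first equality of (5), this gives

$$\sum_{e\text{ ending at }v}\mu(e,e')=\frac{\beta_v}{\beta_{v'}}\,p(v,v').$$

Symmetrically, for fixed $u'$ and $e:u\to v$,

$$\sum_{e'\text{ starting at }u'}\mu(e,e')=\frac{\beta_{u'}}{\beta_u}\,q(u,u').$$

Sum $\mu(e,e')/(\beta_v\beta_{u'})$ over all $e$ ending at $v$ and all $e'$ starting at $u'$. The two orders of summation give

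$$(pK_{M'})(v,u')=(K_Mq)(v,u').$$

Thus $P=p/|\Omega/H|$ and $Q=q/|\Omega/G|$ satisfy $K_MQ=P(cK_{M'})$, as required. ∎

### 5.3 Proof of Theorem A

Passing to a subgroup of index $n$ multiplies its covolume by $n$ and divides its core by $n$. So in part 1 we may assume that $M,M'$ are as in (F1).

Given a coupling, Proposition 5.3, Lemma 2.1 and Proposition 2.2 show that $\kappa(M)=c\,\kappa(M')$ with $c=|\Omega/H|/|\Omega/G|$. Cores are nonzero, so they determine $c$.

Conversely, suppose that the cores are proportional. Apply Proposition 4.2 once in each piece of each manifold. This preserves $K$ and the OE class, and afterwards every piece meets the boundary. For such manifolds $\kappa^+=\kappa$. By Theorem B the new manifolds are commensurable, so $G$ and $H$ are ME.

Part 2 follows from part 1. Indeed, ME groups have an ergodic coupling, and two groups are OE exactly when they have an ergodic coupling with equal covolumes [Fu, Ga3]. ∎

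## 6. Proof of Theorem C

For a tree of diameter at least 3, all pieces of the associated manifold meet the boundary, so $\kappa^+=\kappa$. Theorem C therefore follows from Theorems A and B and the next proposition.

**Proposition 6.1.** *Suppose that distinct vertices of $\Lambda$ have distinct stars. If $G=A_\Lambda$ is ME to a graph manifold group $H$, then $\Lambda$ is a tree of diameter at least 3.*

We use the following standard facts about RAAGs. The centraliser of a generator $v$ is $A_{\operatorname{st}(v)}$. Distinct conjugates of a generator do not commute. Roots are unique. Two noncommuting elements generate a free group [Ba].

*Proof.* We may assume that $H$ is the group of a plumbed manifold, with Bass–Serre tree $T'$. Fix a coupling $\Omega$. The group $H$ is nonamenable with vanishing first $\ell^2$-Betti number, so $\Lambda$ is connected and not complete.

Call a vertex of $\Lambda$ *essential* if its star is not complete. Let $T$ be the graph whose vertices are the conjugates of essential generators, adjacent when they commute. Interior vertices of geodesics of $\Lambda$ are essential. So the essential vertices span a connected subgraph of $\Lambda$, and every generator commutes with one of them. It follows that $T$ is connected.

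For $v\in V(T)$, let $G_v$ be its centraliser and $Z_v=\langle v\rangle$. Lemma 5.2(b) defines equivariant maps $\theta_\omega:V(T)\to V(T')$ and sets $\Omega_{v,v'}$, as before. Each non-null $\Omega_{v,v'}$ is a $(G_v,H_{v'})$-space. By Lemma 5.2(c), it has a $Z_v$-section $\alpha'_{v,v'}$ to $F_{v'}$. We show in four steps that $\theta_\omega$ is a graph isomorphism.

*Commuting vertices have images at distance at most 1.* If $u$ commutes with $v$, then $\omega\mapsto(\alpha'_{v,v'}(\omega),\theta_\omega(u))$ is a $Z_v$-section on $\Omega_{v,v'}$. Where $d(v',\theta_\omega(u))\ge2$, its values have trivial stabiliser in $H_{v'}$. Apply Lemma 5.1(a).

*Noncommuting vertices have images at distance at least 2.* Suppose that $u,v$ do not commute, that $d(u',v')\le1$, and that $\Omega_{u,u'}\cap\Omega_{v,v'}$ is non-null. Choose a non-null subset $U$ of this intersection that injects into $\Omega/H$, and on which $\alpha'_{u,u'}$ and $\alpha'_{v,v'}$ are constant. If $\omega\in U$ and $v^n\omega\in hU$, then $h\in Z_{v'}$ by equivariance. The same holds for $u$ and $Z_{u'}$.

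Let $A$ be the abelian group $Z_{u'}Z_{v'}$. The first return maps of $u,v$ to the image of $U$ in $\Omega/H$ lift to automorphisms of $AU$. These are piecewise positive powers of $u,v$, and they commute with $A$. Since $\langle u,v\rangle$ is free, they define a free action of $F_2$. This action has a fundamental domain, because its orbits lie in $G$-orbits. So $AU$ is an $(F_2,A)$-space, contradicting Lemma 5.1(b) with $S$ a point.

*Injectivity.* Suppose that $\theta_\omega(u)=\theta_\omega(v)$ on a non-null set. By the previous step, $u$ and $v$ commute. Let $g\in G_v$. By Poincaré recurrence in $\Omega/H$, there is $n\ge1$ such that $u$ and $g^nug^{-n}$ have the same image on a non-null set. They therefore commute, so they are equal, and so $g\in G_u$. By symmetry $G_u=G_v$. Hence $u,v$ are conjugates of generators with the same star, that is, of the same generator. As they commute, $u=v$.

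*Surjectivity.* The image of $\theta_\omega$ spans a subtree, which depends only on $G\omega$. Fix $v'$. When $v'$ is outside this subtree, record the edge at $v'$ pointing towards it. Pushing forward the measure on $\Omega/G$ gives a finite $H_{v'}$-invariant measure on the edges at $v'$. All orbits of such edges are infinite, so this measure is zero.

Thus $T$ is a tree with at least one edge. By (3), the non-null sets $\Omega_{v,v'}$ and $\Omega_{e,e'}$ are couplings of the corresponding stabilisers. In particular, the edge stabilisers of $T$ are amenable. So $\operatorname{st}(u)\cap\operatorname{st}(v)$ is complete for adjacent essential vertices $u,v$, and hence for all adjacent vertices. It follows that every link in $\Lambda$ is a disjoint union of complete graphs. Thus $G_v/Z_v$ is a free product of abelian groups.

Lemma 5.2(c) now applies in both directions, so Steps 3 and 5 of Proposition 5.3 hold unchanged. Given an edge $e:u\to v$ of $T$, choose $e'$ and a non-null invariant set $U\subseteq\Omega_{e,e'}$ on which both stretch functions are bounded away from zero. The right-hand term of (5) is finite, so $|U/(Z_u\times Z_v)|<\infty$. Hence $Z_u\times Z_v$ has finite index in $G_e$.

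This means that no triangle of $\Lambda$ contains two essential vertices. No triangle contains two inessential vertices either, since these would have equal stars. So $\Lambda$ has no triangles, and its inessential vertices are leaves. Its essential vertices span a subtree of $T$. Therefore $\Lambda$ is a tree. It is not a star, because $T$ has an edge. ∎

## 7. Connected sums and forests

Let $\mathcal Z$ be the class of fundamental groups of compact orientable 3-manifolds, with empty or toral boundary, whose prime summands have no hyperbolic piece. A nontrivial $G\in\mathcal Z$ is a free product $G_1*\dots*G_n$ of nontrivial groups. Each factor is amenable, or a graph manifold group, or *Seifert*, meaning the group of a Seifert manifold with hyperbolic base.

By Proposition 4.2, applied to a finite cover, every Seifert group is ME to $\mathbb Z\times F_2$. This group has a self-coupling with unequal covolumes, so it is not ME to a graph manifold group. If $n=1$ or $G=\mathbb Z/2*\mathbb Z/2$, the ME classes are therefore the finite groups, the infinite amenable groups [OW], the Seifert groups, and the classes of Theorem A.

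The remaining groups are exactly those with positive first $\ell^2$-Betti number, which is then

$$b(G)=n-1-\sum_i1/|G_i|.$$

For an ME class $\mathfrak c$ of graph manifold groups, put $\operatorname{vol}_{\mathfrak c}(G)=\sum_{G_i\in\mathfrak c}\operatorname{vol}(G_i)$.

**Theorem D.** *Let $G,H\in\mathcal Z$ have positive first $\ell^2$-Betti numbers. They are ME if and only if*

1. *both or neither have a Seifert factor, and*
2. *$\operatorname{vol}_{\mathfrak c}(G)/b(G)=\operatorname{vol}_{\mathfrak c}(H)/b(H)$ for every $\mathfrak c$.*

*For RAAGs over forests in which no component is a single edge, ME is equivalent to commensurability.*

The first half of the proof is an instance of Bass–Serre rigidity [AG]. The second resembles the construction in [DHKT] for free products of products of free groups.

*Proof. Necessity.* Let $\Omega$ be a coupling, and let $T,T'$ be the Bass–Serre trees of the free products. By Lemma 5.1(a), an infinite subgroup $A\le G$ has at most one $A$-section to $V(T')$. Such a section is therefore invariant under the normaliser of $A$.

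Lemma 5.2(a) gives a section for each fibre subgroup. For a Seifert factor, this section is invariant under the factor. For a graph manifold factor, pass to a plumbed cover. Adjacent fibres commute, so all fibres have the same section. It is invariant under the group of the cover, which permutes the fibres. It is then invariant under the whole factor, which normalises an infinite subgroup of that group.

By Lemma 5.1(b), these sections take values in vertices with nonamenable stabiliser. Step 1 of Proposition 5.3 now gives equivariant bijections between the vertices of $T$ and of $T'$ with nonamenable stabiliser. For nonamenable factors $G_i,H_j$, we obtain sets $\Omega_{ij}$, each null or a coupling of $G_i$ and $H_j$, with

$$\sum_i|\Omega_{ij}/G_i|=|\Omega/G|,\qquad\sum_j|\Omega_{ij}/H_j|=|\Omega/H|.$$

Condition 1 follows. For $G_i,H_j\in\mathfrak c$, Theorem A gives

$$|\Omega_{ij}/H_j|\operatorname{vol}(G_i)=|\Omega_{ij}/G_i|\operatorname{vol}(H_j).$$

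Summing, we get $|\Omega/H|\operatorname{vol}_{\mathfrak c}(G)=|\Omega/G|\operatorname{vol}_{\mathfrak c}(H)$. The same identity holds for $b$ [Ga2], which proves condition 2.

*Sufficiency.* By necessity, we may replace $G,H$ with ME groups in $\mathcal Z$. Pass to the kernel of a map to a product of suitable nontrivial finite quotients of the factors. Then all factors are infinite, one is $\mathbb Z$, and all Seifert pieces of nonamenable factors are oriented circle bundles over orientable surfaces of positive genus.

Free products of OE groups are OE [Ga3]. So by [OW] and Proposition 4.2, we may assume that each factor is $\mathbb Z$, some $\mathbb Z\times F_k$, or the group of a graph manifold all of whose pieces meet the boundary. For the forests in the statement, this last replacement is not needed. We show that $G$ and $H$ are now commensurable.

For each class $\mathfrak c$ that occurs, Theorem B gives a group $L_{\mathfrak c}$ that embeds with finite index in every factor of $G$ or $H$ belonging to $\mathfrak c$. There is also a group $L_0=\mathbb Z\times F_m$ that embeds in every Seifert factor with any sufficiently divisible index. Let $t$ be a positive common multiple of the numbers of Seifert factors of $G$ and $H$, or $t=0$ if there are none.

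For a sufficiently divisible $d$, let $G$ act on $d$ points as follows.

* The $\mathbb Z$ factors act transitively.
* The factors in $\mathfrak c$ act with all stabilisers isomorphic to $L_{\mathfrak c}$.
* The Seifert factors act with all stabilisers isomorphic to $L_0$, and have $t$ orbits in total.

By Kurosh's theorem, a point stabiliser is the free product of a free group, $t$ copies of $L_0$, and $d\operatorname{vol}_{\mathfrak c}(G)/\operatorname{vol}(L_{\mathfrak c})$ copies of each $L_{\mathfrak c}$.

Do the same for $H$ with index $d'$, choosing $d,d'$ so that $d\,b(G)=d'\,b(H)$. By condition 2, the numbers of copies of $L_{\mathfrak c}$ agree. The two stabilisers have the same first $\ell^2$-Betti number, so their free ranks agree too. Hence they are isomorphic.

This proves the last assertion for disconnected forests. For connected ones it follows from Theorem C, together with the commensurability of the groups $\mathbb Z\times F_k$, $k\ge2$. ∎
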